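\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\cost}{\operatorname{cost}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\E}{\mathbf{E}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}

\title{Feedback arc set with metric weights\\ has an approximation scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized polynomial-time approximation scheme for minimum feedback arc set on the instances where the total weight of the two arcs joining each pair of vertices defines a metric. These instances include the aggregation of rankings with ties, arc weights satisfying the triangle inequality, and bipartite tournaments, for which the best ratios known to us were $3/2$, $2$ and $4$ respectively. The main tool also gives an approximation scheme for maximum cut on interval graphs, and more generally on cocomparability graphs.
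\end{abstract}

\section*{Introduction}

A \emph{ranking} of a set $V$ of $n$ vertices is a linear order on $V$. Suppose that placing $u$ before $v$ costs an integer $c(u,v)\geq0$. The \emph{cost} of a ranking is the sum of $c(u,v)$ over the pairs in which $u$ precedes $v$, and the \emph{feedback arc set problem} asks for a ranking of minimum cost $\opt$. An instance is \emph{metric} if
\[
  d(u,v)=c(u,v)+c(v,u),\qquad d(v,v)=0,
\]
is a metric on $V$. Throughout the paper, a metric may vanish on pairs of distinct points.

The problem is NP-hard already for tournaments~\cite{Alon,CTY}, where $d$ equals $1$ on all distinct pairs. Kenyon-Mathieu and Schudy~\cite{KMS} found a polynomial-time approximation scheme for the case where all values of $d$ on distinct pairs are within a constant factor of each other. Their theorem covers tournaments and the Kemeny aggregation of full rankings. It does not cover the following three problems, all of which are metric.

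The first is the \emph{aggregation of rankings with ties}, also called partial rank aggregation. Each voter supplies an ordered partition of $V$, and $c(u,v)$ counts the voters who put $v$ in an earlier part than $u$. Then $d(u,v)$ counts the voters who separate $u$ from $v$, which is a metric. Ailon~\cite{Ailon} gave a $3/2$-approximation and left open the existence of an approximation scheme. Mathieu and Mauras~\cite{MM} obtained one for top-lists, where only the last part may contain several vertices.

The second is \emph{feedback arc set with the triangle inequality}, where $c(u,v)\leq c(u,z)+c(z,v)$ for all distinct $u,v,z$. It was studied by Ailon, Charikar and Newman~\cite{ACN} and by van Zuylen and Williamson~\cite{vZW}, and has a $2$-approximation.

The third is \emph{feedback arc set in bipartite tournaments}, where $d$ equals $1$ across a bipartition and $0$ inside its parts. It is NP-hard~\cite{GHM} and has a $4$-approximation~\cite{Gupta,vZ}. An equivalent task is to change as few adjacencies as possible between the two sides of a bipartite graph so that no induced matching of size two remains (see~\cite[Theorem~5]{JV}).

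To our knowledge, these ratios have not been improved, and the existence of an approximation scheme has remained open in all three cases. We give one for every metric instance.

\begin{thm}\label{thm:main}
For every fixed $\epsilon>0$, a randomized polynomial-time algorithm finds, in every metric instance of the feedback arc set problem, a ranking of expected cost at most $(1+\epsilon)\opt$.
\end{thm}

The theorem also applies to multipartite tournaments with any number of parts. The exponent of $n$ in the running time is $2^{O(\epsilon^{-1}\log\epsilon^{-1})}$, so the algorithm is much slower than those of~\cite{KMS,MM} on the instances that they handle.

The plan of the proof resembles that of de Joannis de Verclos's theorem that chordal graphs are easily testable~\cite{JV}. There, every vertex is pinned to a point of a tree, the tree is cut into sections by gates, and the coarse shapes of the vertices become the colors of a list coloring problem that is decided by a random sample. We pin every vertex to its position in a reference ranking and take similar steps. The difficulty is that an error of $\epsilon n^2$ is no longer acceptable. Each vertex therefore needs its own gates and its own sample.

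Improving a reference ranking by additive approximation is an idea of~\cite{KMS}. Windows around the reference positions, followed by dynamic programming, were used for tournaments by Karpinski and Schudy~\cite{KS}.

\subsubsection*{Structure of the paper}

Section~\ref{sec:coloring} states an approximation result for coloring problems on interval graphs (Theorem~\ref{thm:coloring}) and applies it to maximum cut. The next three sections reduce ranking to such a problem. Section~\ref{sec:displacement} bounds how far the vertices move between two rankings. Section~\ref{sec:pinned} confines the vertices to intervals whose intersection graph has small weight (Lemma~\ref{lem:pinned}). Section~\ref{sec:gates} keeps a bounded number of positions in each interval (Lemma~\ref{lem:lists}). These results are combined in Section~\ref{sec:proof}.

\section{A coloring problem on interval graphs}
\label{sec:coloring}

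Dense coloring problems can be approximated by trying all the colorings of a small sample, as shown by Arora, Karger and Karpinski~\cite{AKK} and by Goldreich, Goldwasser and Ron~\cite{GGR}. Fernandez de la Vega and Kenyon~\cite{FK} treated maximum cut with metric weights. Sampling theorems for private lists and for large sets of colors can be found in~\cite[Theorem~2]{JV} and~\cite{BCCFM}. In these results, the error is proportional to the weight of all pairs of vertices. We need it to be proportional to the weight of the edges of an interval graph, which can be far smaller.

Let $d$ be a metric on $V$ and let $J=(J_v)_{v\in V}$ be a family of closed intervals. Two distinct vertices form an \emph{edge} if their intervals intersect. We write $N(v)$ for the neighborhood of $v$ in the resulting graph, and set
\[
  \deg(v)=\sum_{u\in N(v)}d(u,v),\qquad W(J)=\frac12\sum_{v\in V}\deg(v).
\]
The \emph{weight} of a set of pairs is the sum of $d$ over this set, so $W(J)$ is the weight of the edges.

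\begin{definition}
An \emph{interval coloring problem} consists of $d$ and $J$ as above, together with
\begin{enumerate}
\item a non-empty list $L_v$ of colors for every vertex $v$; and
\item a function $g_{uv}:L_u\times L_v\to[0,d(u,v)]$ for every edge $uv$, with the convention $g_{vu}(b,a)=g_{uv}(a,b)$.
\end{enumerate}
A \emph{coloring} $\phi$ chooses $\phi(v)\in L_v$ for every $v$. Its cost is the sum of $g_{uv}(\phi(u),\phi(v))$ over the edges.
\end{definition}

\begin{thm}\label{thm:coloring}
Let $q\geq2$ and $0<\eta<1$. Given an interval coloring problem with lists of size at most $q$, a randomized algorithm finds a coloring whose expected cost exceeds the minimum by at most $\eta W(J)$. Its running time is $n^{O(\eta^{-3}q\log q)}$ times a polynomial in the size of the input.
\end{thm}

The proof is given in the appendix. As a first example, consider the maximum cut problem. It is NP-hard on interval graphs~\cite{ABMR} and on permutation graphs~\cite{FMOS}. For interval graphs, the best ratio that we know of is due to Ahn, DeHaan, Kim and Lee~\cite{ADKL}, and exceeds the Goemans--Williamson constant $0.878\ldots$ by a very small amount. Both classes consist of \emph{cocomparability graphs}, whose edges are the incomparable pairs of a partial order.

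\begin{cor}\label{cor:cut}
Let $0<\epsilon<1$. In an unweighted cocomparability graph, a cut whose expected size is at least $1-\epsilon$ times the maximum can be found in time $n^{O(\epsilon^{-3})}$.
\end{cor}

\begin{proof}
Let $G$ be the graph. Compute a corresponding partial order, which takes polynomial time~\cite{Golumbic}, and number the vertices $1,\dots,n$ along a linear extension. Let $\delta_v$ be the number of neighbors of $v$ in $G$, and set $J_v=[v-\delta_v,v+\delta_v]$.

If $u<z<v$ and $uv\in E(G)$, then transitivity forces $z$ to be adjacent to $u$ or to $v$. Hence $v-u\leq\delta_u+\delta_v$, and $J_u$ meets $J_v$. Moreover, if $J_u$ meets $J_v$ and $\delta_u\leq\delta_v$, then $|u-v|\leq2\delta_v$. With $d=1$ on distinct pairs, this gives $W(J)\leq\sum_v4\delta_v=8|E(G)|$.

Take two colors, and let $g_{uv}(a,b)$ be $1$ if $uv\in E(G)$ and $a=b$, and $0$ otherwise. Theorem~\ref{thm:coloring} with $\eta=\epsilon/16$ has expected error at most $\epsilon|E(G)|/2$. A maximum cut has at least $|E(G)|/2$ edges.
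\end{proof}

\section{Displacements and inversions}
\label{sec:displacement}

From now on, we fix a metric instance and a reference ranking. We identify $V$ with $\{1,\dots,n\}$ so that the reference ranking is the natural order. An integer thus denotes both a vertex and a position. Intervals consist of integers, and $[a,b]$ is the interval with ends $a$ and $b$, whichever is the larger. For $I\subseteq V$, put $d(v,I)=\sum_{z\in I}d(v,z)$.

Any other ranking is described by a permutation $y$, where $y_v$ is the position of $v$. An \emph{inversion} is a pair $u<v$ with $y_u>y_v$. Let $\Delta(y)$ be the weight of the inversions.

The next lemma is a metric version of an inequality of Diaconis and Graham~\cite{DG}. Related weighted versions are due to Kumar and Vassilvitskii~\cite{KV}.

\begin{lemma}\label{lem:footrule}
Every permutation $y$ satisfies $\sum_{v}d(v,[v,y_v])\leq6\Delta(y)$.
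\end{lemma}

\begin{proof}
By left-right symmetry, it is enough to show that the vertices moving to the right contribute at most $3\Delta(y)$. Their contribution is the weight of the pairs $(u,v)$ with $u<v\leq y_u$. The inversions among these pairs weigh at most $\Delta(y)$. The others satisfy
\[
  u<v\leq y_u<y_v,
\]
and we call them \emph{parallel}.

Fix a parallel pair $(u,v)$ and set
\[
  S_{uv}=\{s: s>v,\ y_s<y_u\},\qquad T=\{s: s\leq v,\ y_s\geq y_u\}.
\]
Counting the vertices $s$ with $y_s<y_u$ gives $y_u-1=|S_{uv}|+v-|T|$, that is,
\[
  |S_{uv}|=(y_u-v)+(|T|-1).
\]
This number is positive because $u,v\in T$.

If $(u,v')$ is parallel, then either $v<v'\leq y_u$ or $v'\in T\setminus\{u\}$. If $(u',v)$ is parallel, then either $v\leq y_{u'}<y_u$ or $u'\in T\setminus\{v\}$. Thus at most $|S_{uv}|$ parallel pairs have first vertex $u$, and at most $|S_{uv}|$ have second vertex $v$.

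Let $\iota(w)$ be the weight of the inversions whose smaller vertex is $w$, so that $\sum_w\iota(w)=\Delta(y)$. Every $s\in S_{uv}$ is larger than $u$ and $v$ and forms an inversion with both. Averaging $d(u,v)\leq d(u,s)+d(v,s)$ over $S_{uv}$ gives
\[
  d(u,v)\leq\frac{\iota(u)}{|S_{uv}|}+\frac{\iota(v)}{|S_{uv}|}.
\]
By the previous paragraph, each of the two terms sums to at most $\Delta(y)$ over all parallel pairs.
\end{proof}

\section{Pinned intervals}
\label{sec:pinned}

Let $C$ be the cost of the reference ranking, and let $\gamma(v)$ be the part of this cost that comes from pairs containing $v$. Thus $\sum_v\gamma(v)=2C$.

It is convenient to let several vertices share a position. A \emph{placement} is any map $y:V\to V$. It defines a ranking by increasing values of $y$, with ties broken by the reference ranking, and $\cost(y)$ denotes the cost of this ranking. A placement is \emph{simple} if the vertices $v$ with $y_v\neq v$ have distinct positions. In that case, each position holds at most two vertices.

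\begin{definition}
A family $J=(J_v)_{v\in V}$ of intervals of $V$ is \emph{pinned} if $v\in J_v$ for every $v$. A placement $y$ \emph{fits} $J$ if $y_v\in J_v$ for every $v$.
\end{definition}

To \emph{reset} a set $B$ in a placement $y$ is to replace $y_v$ by $v$ for every $v\in B$. Resetting keeps a placement simple.

\begin{lemma}\label{lem:reset}
Resetting $B$ increases the cost of a placement $y$ by at most
\[
  \sum_{v\in B}\Bigl(\gamma(v)+\sum_{u\notin B:\ v\in[u,y_u]}d(u,v)\Bigr).
\]
\end{lemma}

\begin{proof}
The pairs disjoint from $B$ keep their order. Consider a pair $uv$ with $v\in B$. If its new order is that of the reference ranking, its new cost is counted in $\gamma(v)$. Otherwise $u\notin B$ and $v\in[u,y_u]$, and its new cost is at most $d(u,v)$.
\end{proof}

We now show that some nearly optimal placement fits a pinned family of small weight, which can be found without knowing an optimal ranking.

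\begin{lemma}\label{lem:pinned}
For $0<\epsilon\leq1/2$, there is $b=2^{O(\epsilon^{-1}\log\epsilon^{-1})}$, with $b\geq 1$, for which one can compute in polynomial time a pinned family $J$ such that
\begin{itemize}
\item $W(J)\leq bC$; and
\item some simple placement of cost at most $\opt+\epsilon C/2$ fits $J$.
\end{itemize}
\end{lemma}

\begin{proof}
\setcounter{claim}{0}
We first give each vertex an interval that is long enough. We then shorten the intervals so that few of them end at the same position, which bounds the weight of the intersecting pairs. Set
\[
  m=\lceil104/\epsilon\rceil,\qquad a=2(2m+1)^m,\qquad
  k=\lceil8a/\epsilon\rceil,\qquad b=(2k+1)a.
\]

Starting from $I^0_v=\{v\}$, define
\[
  \beta_j(v)=\gamma(v)+\sum_{u:\ v\in I^j_u}d(u,v),\qquad
  I^{j+1}_v=\{p\in V: d(v,[v,p])\leq m\beta_j(v)\}.
\]
Each $I^j$ is a pinned family, and $I^j_v\subseteq I^{j+1}_v$ by induction on $j$. Put
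\[
  A_j=\sum_v\beta_j(v)=2C+\sum_vd(v,I^j_v).
\]
Since $d(v,I^{j+1}_v)\leq2m\beta_j(v)$, we have $A_{j+1}\leq2C+2mA_j\leq(2m+1)A_j$. As $A_0=2C$, it follows that
\begin{equation}\label{eq:size}
  A_m\leq aC.
\end{equation}

\begin{claim}\label{cl:long}
Some simple placement $y'$ of cost at most $\opt+\epsilon C/4$ fits $I^m$.
\end{claim}
\begin{proof}
Let $y$ be the permutation of an optimal ranking. On an inversion $uv$, this ranking and the reference ranking together pay $d(u,v)$. Hence $\Delta(y)\leq\opt+C\leq2C$, and Lemma~\ref{lem:footrule} gives
\begin{equation}\label{eq:moves}
  \sum_vd(v,[v,y_v])\leq12C.
\end{equation}
Consequently, the numbers
\[
  \lambda(v)=\gamma(v)+\sum_{u:\ v\in[u,y_u]}d(u,v)
\]
sum to at most $14C$. The sets $B_j=\{v:y_v\notin I^j_v\}$ decrease with $j$, so there is $j\in\{0,\dots,m-1\}$ such that the sum of $\lambda$ over $B_j\setminus B_{j+1}$ is at most $14C/m$.

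Let $y'$ be obtained from $y$ by resetting $B_j$. It is simple and fits $I^j$, hence also $I^m$. Consider the term of a vertex $v\in B_j$ in Lemma~\ref{lem:reset}. This term is at most $\lambda(v)$. It is also at most $\beta_j(v)$, because $[u,y_u]\subseteq I^j_u$ for every $u\notin B_j$. For $v\in B_{j+1}$, we have $\beta_j(v)<d(v,[v,y_v])/m$. Using the first bound on $B_j\setminus B_{j+1}$ and the second on $B_{j+1}$, we deduce from~\eqref{eq:moves} that
\[
  \cost(y')\leq\opt+\frac{14C}{m}+\frac{12C}{m}\leq\opt+\frac{\epsilon C}{4}.\qedhere
\]
\end{proof}

We now choose $J_v=[\ell_v,r_v]\subseteq I^m_v$. Process the vertices in non-increasing order of $\beta_m$. In its turn, $v$ \emph{takes} the largest position $p\in I^m_v$ with $p>v$ that has been taken fewer than $k$ times, and we set $r_v=p$. If no such position exists, $v$ takes nothing and $r_v=v$. The left ends $\ell_v$ are chosen by the symmetric procedure, with separate counters.

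The family $J$ is pinned. For each position $p$, at most $k$ vertices $v<p$ have $r_v=p$, and at most $k$ vertices $v>p$ have $\ell_v=p$.

\begin{claim}\label{cl:short}
Some simple placement of cost at most $\opt+\epsilon C/2$ fits $J$.
\end{claim}
\begin{proof}
Let $y'$ be given by Claim~\ref{cl:long}, and suppose that $y'_v>r_v$. The position $y'_v$ belongs to $I^m_v$ and is larger than $v$. It must therefore have been taken by $k$ vertices before the turn of $v$, and each such vertex $u$ satisfies $\beta_m(u)\geq\beta_m(v)$. Since $y'$ is simple, these groups of $k$ vertices are disjoint for different $v$. Thus
\[
  \sum_{v:\ y'_v>r_v}\beta_m(v)\leq\frac{A_m}{k}.
\]
The same bound holds for the vertices with $y'_v<\ell_v$.

Reset all the vertices with $y'_v\notin J_v$. As $y'$ fits $I^m$, the term of $v$ in Lemma~\ref{lem:reset} is at most $\beta_m(v)$. By~\eqref{eq:size}, the cost grows by at most $2aC/k\leq\epsilon C/4$.
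\end{proof}

\begin{claim}\label{cl:weight}
$W(J)\leq bC$.
\end{claim}
\begin{proof}
By~\eqref{eq:size}, $\sum_vd(v,J_v)\leq aC$. This sum bounds the weight of the edges $uv$ with $u\in J_v$ or $v\in J_u$.

Every other edge, written with $u<v$, satisfies $u<\ell_v\leq r_u<v$. Set $z=\lfloor(\ell_v+r_u)/2\rfloor$. Then $z\in J_u\cap J_v$ and $u<z<v$, and we use the inequality
\[
  d(u,v)\leq d(u,z)+d(v,z).
\]
Given $u$ and $z$, there are two possible values of $\ell_v$, and thus at most $2k$ possible vertices $v$. In the same way, $v$ and $z$ leave at most $2k$ choices for $u$. Each term $d(w,z)$ with $z\in J_w$ is therefore used at most $2k$ times, the role of $w$ being determined by the sign of $z-w$. These edges weigh at most $2kaC$ in total.
\end{proof}

Claims~\ref{cl:short} and~\ref{cl:weight} give the two required properties.
\end{proof}

\section{Gates and sections}
\label{sec:gates}

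An interval $J_v$ may contain many positions, whereas Theorem~\ref{thm:coloring} requires short lists. We cut $J_v$ into sections and keep one position in each.

A \emph{gap} is a pair $\{z,z+1\}$ of consecutive integers. It is an \emph{inner gap} of an interval if it is contained in that interval. Suppose that the inner gaps of an interval carry non-negative masses of sum $\mu$, and let $h$ be a positive integer. Scan the gaps from left to right, and cut at a gap whenever it brings the mass accumulated since the last cut above $\mu/h$. This makes at most $h-1$ cuts, and the inner gaps of each piece have total mass at most $\mu/h$. We call this an \emph{$h$-division}.

\begin{lemma}\label{lem:lists}
Given a pinned family $J$ and a positive integer $h$, one can compute in polynomial time lists $L_v\subseteq J_v$ of size at most $(h+2)^2$ with the following property. For every simple placement $y$ that fits $J$, there is a placement $y'$ with $y'_v\in L_v$ for all $v$ and
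\[
  \cost(y')\leq\cost(y)+\frac{18W(J)}{h}.
\]
\end{lemma}

\begin{proof}
\setcounter{claim}{0}
We cut each interval twice: first according to the distances from its own vertex, and then according to the cuts made by its neighbors.

Give each inner gap $\{z,z+1\}$ of $J_v$ the mass $d(v,z)+d(v,z+1)$. Take an $h$-division, and make at most two more cuts so that $\{v\}$ is a piece. Call the pieces the \emph{blocks} of $v$. Every block $P$ with at least two points satisfies
\begin{equation}\label{eq:block}
  d(v,P)\leq\frac{2d(v,J_v)}{h},
\end{equation}
since each of its points belongs to one of its inner gaps. The \emph{gates} of $v$ are the gaps where we have cut, together with the two gaps that delimit $J_v$. There are at most $h+3$ of them.

Next, give each inner gap of $J_v$ a new mass, equal to the sum of $d(u,v)$ over the vertices $u\in N(v)$ that have this gap as a gate. The total mass is at most $(h+3)\deg(v)$. Take an $h(h+3)$-division for these masses. The pieces of its common refinement with the blocks are the \emph{sections} of $v$. There are at most $h(h+3)+h+1\leq(h+2)^2$ sections, and the inner gaps of each have new mass at most $\deg(v)/h$. Let $L_v$ be the set of the smallest points of the sections of $v$.

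Now let $y$ be a simple placement that fits $J$. Let $P_v$ and $Q_v$ be the block and the section of $v$ that contain $y_v$, and set $y'_v=\min Q_v$. A pair is \emph{flipped} if $y$ and $y'$ order it differently. It is enough to bound the weight of the flipped pairs by $18W(J)/h$.

If $uv$ is flipped, then $Q_u$ meets $Q_v$, so $uv$ is an edge. Call this pair \emph{exceptional} if a gate of $u$ is an inner gap of $Q_v$, or a gate of $v$ is an inner gap of $Q_u$.

\begin{claim}
The exceptional pairs weigh at most $2W(J)/h$.
\end{claim}
\begin{proof}
For a fixed $v$, the sum of $d(u,v)$ over the neighbors $u$ with a gate inside $Q_v$ is at most the new mass of the inner gaps of $Q_v$, and hence at most $\deg(v)/h$. Sum this bound over $v$.
\end{proof}

\begin{claim}
The other flipped pairs weigh at most $16W(J)/h$.
\end{claim}
\begin{proof}
Let $uv$ be such a pair. The interval $Q_v$ meets $P_u$ and has no gate of $u$ as an inner gap, so $Q_v\subseteq P_u$. Likewise, $Q_u\subseteq P_v$. Hence $P_u\cap P_v$ contains $y_u$ and $y_v$, and therefore also
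\[
  z=\lfloor(y_u+y_v)/2\rfloor.
\]
If $y_u\neq y_v$, both blocks have at least two points, and we use $d(u,v)\leq d(u,z)+d(v,z)$. If $y_u=y_v$, then, as $y$ is simple, we may assume that $y_v=v=z$. In this case $P_v=\{v\}$ and $y'_v=y_v$. Since the pair is flipped, $y'_u\neq y_u$, so $P_u$ has at least two points. We then use $d(u,v)=d(u,z)$.

In both cases, we have used only terms $d(w,z)$ with $z\in P_w$ and $|P_w|\geq2$. Given $w$ and $z$, the other vertex of the pair has two possible positions, each holding at most two vertices. So every term is used at most four times. By~\eqref{eq:block}, the total is at most
\[
  \frac8h\sum_wd(w,J_w)\leq\frac8h\sum_w\deg(w)=\frac{16W(J)}{h}.
\]
The inequality holds because $J$ is pinned, so that $J_w\setminus\{w\}\subseteq N(w)$.
\end{proof}

Adding the two bounds proves the lemma.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}
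\setcounter{claim}{0}

We may assume that $\epsilon\leq1$. Set $\delta=\epsilon/4$. The algorithm repeats the following improvement step.

\begin{claim}\label{cl:step}
From a ranking of cost $C$, one can compute in polynomial time a random ranking of expected cost at most $\opt+\delta C$.
\end{claim}
\begin{proof}
Use the given ranking as the reference. Let $b$ and $J$ be given by Lemma~\ref{lem:pinned} with parameter $\delta$, and let $(L_v)_{v\in V}$ be given by Lemma~\ref{lem:lists} with $h=\lceil72b/\delta\rceil$. Some placement chosen from these lists has cost at most
\[
  \opt+\frac{\delta C}{2}+\frac{18bC}{h}\leq\opt+\frac{3\delta C}{4}.
\]

We view the placements chosen from the lists as colorings. For an edge $uv$ with $u<v$, and for $p\in L_u$ and $p'\in L_v$, define
\[
  g_{uv}(p,p')=
  \begin{cases}
    c(u,v)&\text{if }p\leq p',\\
    c(v,u)&\text{if }p>p'.
  \end{cases}
\]
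These values lie in $[0,d(u,v)]$, so they define an interval coloring problem. If $u<v$ is not an edge, then $J_u$ lies entirely to the left of $J_v$, and the pair costs $c(u,v)$ in every placement that fits $J$. The cost of a placement and its cost as a coloring thus differ by a constant.

Apply Theorem~\ref{thm:coloring} with $q=(h+2)^2$ and $\eta=\delta/(4b)$. The expected error is at most $\eta W(J)\leq\delta C/4$. The exponent of $n$ in the running time is $O(\eta^{-3}q\log q)=2^{O(\delta^{-1}\log\delta^{-1})}$.
\end{proof}

We have $\opt=0$ exactly when the digraph with an arc from $v$ to $u$ whenever $c(u,v)>0$ is acyclic. In that case, a topological order is optimal. Otherwise, $\opt\geq1$.

Let $D$ be the weight of all pairs. Start with any ranking, whose cost $C_0$ is at most $D$, and apply Claim~\ref{cl:step} $r=1+\lceil\log_2D\rceil$ times with independent random choices. The number $r$ is polynomial in the size of the input. The successive costs satisfy $\E C_{i+1}\leq\opt+\delta\,\E C_i$, and so
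\[
  \E C_r\leq\frac{\opt}{1-\delta}+\delta^rD
  \leq(1+2\delta)\opt+\delta\leq(1+\epsilon)\opt.
\]
\qed

\begin{thebibliography}{99}

\bibitem{ABMR} R.~Adhikary, K.~Bose, S.~Mukherjee and B.~Roy. Complexity of maximum cut on interval graphs. In \emph{Proc. SoCG}, 2021.

\bibitem{ADKL} J.~Ahn, I.~DeHaan, E.~J. Kim and E.~Lee. Approximating maximum cut on interval graphs and split graphs beyond Goemans--Williamson. In \emph{Proc. APPROX}, 2025.

\bibitem{Ailon} N.~Ailon. Aggregation of partial rankings, $p$-ratings and top-$m$ lists. \emph{Algorithmica}, 57, 2010.

\bibitem{ACN} N.~Ailon, M.~Charikar and A.~Newman. Aggregating inconsistent information: ranking and clustering. \emph{J. ACM}, 55, 2008.

\bibitem{Alon} N.~Alon. Ranking tournaments. \emph{SIAM J. Discrete Math.}, 20, 2006.

\bibitem{AKK} S.~Arora, D.~Karger and M.~Karpinski. Polynomial time approximation schemes for dense instances of NP-hard problems. \emph{J. Comput. System Sci.}, 58, 1999.

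\bibitem{BCCFM} M.~Bernasconi, M.~Castiglioni, A.~Celli, G.~Farina and G.~Malavolta. A subsampling theorem for constraint satisfaction problems with large arity. arXiv:2608.00203, 2026.

\bibitem{CTY} P.~Charbit, S.~Thomass\'e and A.~Yeo. The minimum feedback arc set problem is NP-hard for tournaments. \emph{Combin. Probab. Comput.}, 16, 2007.

\bibitem{Cohen} E.~Cohen. Size-estimation framework with applications to transitive closure and reachability. \emph{J. Comput. System Sci.}, 55, 1997.

\bibitem{CMP} M.~B. Cohen, C.~Musco and J.~Pachocki. Online row sampling. In \emph{Proc. APPROX}, 2016.

\bibitem{DG} P.~Diaconis and R.~L. Graham. Spearman's footrule as a measure of disarray. \emph{J. Roy. Statist. Soc. Ser. B}, 39, 1977.

\bibitem{FK} W.~Fernandez de la Vega and C.~Kenyon. A randomized approximation scheme for metric MAX-CUT. \emph{J. Comput. System Sci.}, 63, 2001.

\bibitem{FMOS} C.~M.~H. de Figueiredo, A.~A. de Melo, F.~S. Oliveira and A.~Silva. MaxCut on permutation graphs is NP-complete. \emph{J. Graph Theory}, 104, 2023.

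\bibitem{GGR} O.~Goldreich, S.~Goldwasser and D.~Ron. Property testing and its connection to learning and approximation. \emph{J. ACM}, 45, 1998.

\bibitem{Golumbic} M.~C. Golumbic. \emph{Algorithmic Graph Theory and Perfect Graphs}. Academic Press, 1980.

\bibitem{GHM} J.~Guo, F.~H\"uffner and H.~Moser. Feedback arc set in bipartite tournaments is NP-complete. \emph{Inform. Process. Lett.}, 102, 2007.

\bibitem{Gupta} S.~Gupta. Feedback arc set problem in bipartite tournaments. \emph{Inform. Process. Lett.}, 105, 2008.

\bibitem{JV} R.~de Joannis de Verclos. Chordal graphs are easily testable. arXiv:1902.06135, 2019.

\bibitem{KS} M.~Karpinski and W.~Schudy. Faster algorithms for feedback arc set tournament, Kemeny rank aggregation and betweenness tournament. In \emph{Proc. ISAAC}, 2010.

\bibitem{KMS} C.~Kenyon-Mathieu and W.~Schudy. How to rank with few errors. In \emph{Proc. STOC}, 2007.

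\bibitem{KV} R.~Kumar and S.~Vassilvitskii. Generalized distances between rankings. In \emph{Proc. WWW}, 2010.

\bibitem{LS} M.~Langberg and L.~J. Schulman. Universal $\epsilon$-approximators for integrals. In \emph{Proc. SODA}, 2010.

\bibitem{MM} C.~Mathieu and S.~Mauras. How to aggregate top-lists: approximation algorithms via scores and average ranks. In \emph{Proc. SODA}, 2020.

\bibitem{vZ} A.~van Zuylen. Linear programming based approximation algorithms for feedback set problems in bipartite tournaments. \emph{Theoret. Comput. Sci.}, 412, 2011.

\bibitem{vZW} A.~van Zuylen and D.~P. Williamson. Deterministic pivoting algorithms for constrained ranking and clustering problems. \emph{Math. Oper. Res.}, 34, 2009.

\end{thebibliography}

\appendix
\section{Proof of Theorem~\ref{thm:coloring}}
\setcounter{claim}{0}

Every vertex will choose its color from the colors of a sample of its neighbors. The loss is estimated in rounds, following the maximum cut argument of~\cite{GGR}. The samples share their random numbers, as in~\cite{Cohen}. We show that the vertices whose intervals contain a given point then sample only $O(\log n)$ vertices altogether, so that all colorings of these samples can be tried. The quantity bounded in Claim~\ref{cl:sens} is a total sensitivity in the sense of~\cite{LS}, and a similar telescoping argument appears in online sampling~\cite{CMP}.

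\begin{proof}
Let $W_0$ be the initial value of $W(J)$. We may assume that $W_0>0$, so $n\geq2$. For $u\neq v$, replace $d(u,v)$ by $\min(d(u,v),W_0)+W_0/n^2$. This is again a metric. It does not decrease on the edges, and the new weight $W$ of the edges is at most $2W_0$. After rescaling all distances and costs, we may assume that
\[
  1\leq d(u,v)\leq2n^2\qquad\text{whenever }u\neq v.
\]
It now suffices to achieve an expected error of $\eta W/2$.

Set $t=\lceil12/\eta\rceil$ and $s=\lceil256q/\eta^2\rceil$. Give each vertex $v$ a uniform random class $\kappa(v)\in\{1,\dots,t\}$. For each class $i$ and each vertex $u$, draw a uniform number $\xi_i(u)\in[0,1]$. All these choices are independent. The numbers $\xi_i(u)$ are only compared with rationals, so their bits can be drawn as needed. For $u\in N(v)$, let
\[
  \pi(v,u)=\min\Bigl(1,\frac{s\,d(u,v)}{\deg(v)}\Bigr),
\]
and define the sample of $v$ by
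\[
  S_v=\{u\in N(v):\xi_{\kappa(v)}(u)\leq\pi(v,u)\}.
\]
The \emph{response} of $v$ to a coloring $\psi$ of $S_v$ is the color $a\in L_v$ that minimizes
\begin{equation}\label{eq:estimate}
  \sum_{u\in S_v}\frac{g_{uv}(\psi(u),a)}{\pi(v,u)},
\end{equation}
with ties broken by a fixed order on $L_v$.

The following colorings serve only in the analysis. Let $\phi_0$ be a fixed optimal coloring. For $i=1,\dots,t$, obtain $\phi_i$ from $\phi_{i-1}$ by simultaneously giving each vertex $v$ of class $i$ its response to the restriction of $\phi_{i-1}$ to $S_v$.

\begin{claim}\label{cl:hybrid}
$\E\cost(\phi_t)\leq\cost(\phi_0)+(4\sqrt{q/s}+2/t)W$.
\end{claim}
\begin{proof}
Condition on $\kappa$ and on $\xi_1,\dots,\xi_{i-1}$, which determine $\phi_{i-1}$. For a vertex $v$ of class $i$, let
\[
  G_v(a)=\sum_{u\in N(v)}g_{uv}(\phi_{i-1}(u),a).
\]
With $\psi=\phi_{i-1}$, the sum~\eqref{eq:estimate} has mean $G_v(a)$. Its variance is at most
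\[
  \sum_{u\in N(v):\ \pi(v,u)<1}\frac{d(u,v)^2}{\pi(v,u)}\leq\frac{\deg(v)^2}{s}.
\]
Bounding the largest squared error by the sum of the squared errors, we see that the largest error over the colors $a\in L_v$ has expectation at most $\sqrt{q/s}\deg(v)$. Therefore
\[
  \E\bigl[G_v(\phi_i(v))-G_v(\phi_{i-1}(v))\bigr]\leq2\sqrt{q/s}\deg(v).
\]
Summed over the vertices of class $i$, these differences account exactly for the change of cost on every edge with at most one end in that class. On an edge $uv$ with both ends in class $i$, whose colors change from $(a,b)$ to $(a',b')$, the missing term is
\[
  g_{uv}(a',b')-g_{uv}(a',b)-g_{uv}(a,b')+g_{uv}(a,b)\leq2d(u,v).
\]
The two ends of an edge have the same class with probability $1/t$, and $\sum_v\deg(v)=2W$. Summing over $i$ gives the claim.
\end{proof}

For a point $p$, let $K_p=\{v:p\in J_v\}$, and set
\[
  \sigma_p(u)=\max\Bigl\{\frac{d(u,v)}{\deg(v)}:v\in K_p\cap N(u)\Bigr\},
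\]
where the maximum of the empty set is $0$. The next claim uses the fact that, on each side of $p$, the neighborhoods of the vertices of $K_p$ are nested.

\begin{claim}\label{cl:sens}
For every point $p$, we have $\sum_u\sigma_p(u)\leq16\ln n$.
\end{claim}
\begin{proof}
Let $u_1,\dots,u_m$ be the vertices whose interval has its right end at least $p$, listed by non-decreasing left end. Put
\[
  M_k=\sum_{1\leq i<j\leq k}d(u_i,u_j).
\]
Let $k\geq3$ and $v\in K_p\cap N(u_k)$. Then $J_v$ meets $J_{u_i}$ for every $i\leq k$, so the sum $R=\sum_{i\leq k}d(v,u_i)$ satisfies $0<R\leq\deg(v)$. The triangle inequality gives
\[
  M_k\leq kR\qquad\text{and}\qquad
  k\,d(v,u_k)\leq\sum_{i\leq k}\bigl(d(v,u_i)+d(u_i,u_k)\bigr)=R+M_k-M_{k-1}.
\]
It follows that
\[
  \frac{d(v,u_k)}{\deg(v)}\leq\frac1k+\frac{M_k-M_{k-1}}{M_k}
  \leq\frac1k+\ln\frac{M_k}{M_{k-1}}.
\]
The right-hand side does not depend on $v$, so it bounds $\sigma_p(u_k)$. For $k\leq2$ we use $\sigma_p(u_k)\leq1$. When $m\geq3$, we have $M_2\geq1$ and $M_m\leq n^4$. In all cases,
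\[
  \sum_{k=1}^m\sigma_p(u_k)\leq2+5\ln n.
\]
By symmetry, the same bound holds for the vertices whose interval has its left end at most $p$. These two sets cover $V$, and $4+10\ln n\leq16\ln n$.
\end{proof}

Let $p_1<\dots<p_r$ be the ends of the intervals, so $r\leq2n$. For $1\leq j\leq r$, put
\[
  X_j=\{(\kappa(v),u):v\in K_{p_j},\ u\in S_v\}.
\]

\begin{claim}\label{cl:small}
With probability at least $1-1/t$, every $X_j$ has size at most $96st\ln n$.
\end{claim}
\begin{proof}
A pair $(i,u)$ belongs to $X_j$ only if $\xi_i(u)\leq s\sigma_{p_j}(u)$. For a fixed $j$, these events are independent, and by Claim~\ref{cl:sens} their probabilities sum to at most $16st\ln n$. By the Chernoff bound, a sum of independent indicators of mean at most $x/6$ reaches $x$ with probability at most $2^{-x}$. The probability of failure is thus at most $2n\cdot2^{-96st\ln n}\leq1/t$.
\end{proof}

We can now describe the algorithm. If some $X_j$ has size greater than $96st\ln n$, it returns any coloring. Otherwise, for each $j$, it enumerates the maps $\psi$ that give every $(i,u)\in X_j$ a color of $L_u$. Such a map defines a coloring of $K_{p_j}$, in which $v$ receives its response to $\psi(\kappa(v),\cdot)$. Let $\Phi_j$ be the set of these colorings. Then
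\[
  |\Phi_j|\leq q^{96st\ln n}=n^{O(\eta^{-3}q\log q)}.
\]
The choice $\psi(i,u)=\phi_{i-1}(u)$ shows that $\Phi_j$ contains the restriction of $\phi_t$ to $K_{p_j}$.

The algorithm returns a cheapest coloring of $V$ among those whose restriction to each $K_{p_j}$ belongs to $\Phi_j$. To find it, note that every vertex belongs to $K_{p_j}$ for a non-empty set of consecutive indices $j$. The colorings in question therefore correspond to the sequences in $\Phi_1\times\dots\times\Phi_r$ whose consecutive terms agree on their common vertices. Every edge is contained in some $K_{p_j}$, and we charge its cost to the first such index. A cheapest sequence is then a shortest path in a graph with layers $\Phi_1,\dots,\Phi_r$, and can be computed in the stated time.

When the event of Claim~\ref{cl:small} holds, the output costs at most $\cost(\phi_t)$. In every case, it costs at most $W$. By Claims~\ref{cl:hybrid} and~\ref{cl:small}, its expected cost is at most
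\[
  \cost(\phi_0)+\Bigl(4\sqrt{q/s}+\frac3t\Bigr)W\leq\cost(\phi_0)+\frac{\eta W}{2}.\qedhere
\]
\end{proof}

\end{document}
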